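\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\C{\mathbf C}
\def\F{\mathbf F}\def\A{\mathbf A}\def\TT{\mathbf T}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cP{\mathcal P}\def\cQ{\mathcal Q}
\def\sM{\mathscr M}\def\sN{\mathscr N}
\def\GQ{\mathcal G_{\Q}}\def\fa{\mathfrak a}\def\tH{\widetilde H}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Cl}{Cl}

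\begin{document}
\title[Stark--Heegner points at primes of good reduction]{Stark--Heegner points at primes of good reduction and the $p$-adic Jacquet--Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach local points on an elliptic curve over $\Q$ to the ideal classes of a real quadratic field, at inert primes of good reduction, using the completed cohomology of a Shimura curve ramified at the prime. For genus characters we prove that these points are global, that up to sign they do not depend on the prime, and that they satisfy a Gross--Zagier formula.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Stark--Heegner points are local points on an elliptic curve $E$ over $\Q$ which are expected to be defined over the ring class fields of a real quadratic field. Darmon \cite{Dar} obtained them by integration on Drinfeld's half-plane, and Bertolini and Darmon \cite{BD} proved that their sums against genus characters are global. This theory and its extensions \cite{Gre,LV,LMH,Mok} live at a prime where $E$ has multiplicative reduction, because the cohomology of the half-plane only sees the Steinberg representation.

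The $p$-adic Langlands programme suggests that this restriction can be lifted. Dospinescu and Le Bras \cite{DLB} showed, as Breuil and Strauch had predicted, that the coverings of the half-plane carry the $p$-adic representations of $\GL_2(\Q_p)$ with supercuspidal smooth vectors. They also observed that the principal series, and with it the case of good reduction, is invisible there \cite[Remarque 1.5]{DLB}. It is visible on the twin tower. By recent work of Li, Su and Wu \cite{LSW}, a principal series has a non-zero locally analytic Jacquet--Langlands transfer, carried by the coherent cohomology of the Lubin--Tate tower, although its smooth transfer vanishes. This article draws an arithmetic consequence. We construct Stark--Heegner points at almost every inert prime of \emph{good} reduction, and we prove for them the analogue of the theorem of Bertolini and Darmon. We know of no earlier construction at such primes.

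\subsection{The main results}

Let $E$ have conductor $N=qM$, where $q$ is a prime not dividing $M$. Let $f$ be its newform, $\phi:X_0(N)\to E$ a modular parametrization, and $V=H^1(E_{\overline\Q},\Q_p)$. Throughout, \emph{$p\ge5$ is a prime of good reduction such that $E[p]$ is irreducible}. By Mazur's theorem this discards only finitely many primes.

Let $B$ be the quaternion algebra of discriminant $pq$, let $D=B\otimes\Q_p$, and let $T=\Q_{p^2}^*/\Q_p^*\subset D^*/\Q_p^*$. Consider the Shimura curves $S_j$ attached to $B$, of level $\Gamma_0(M)$ away from $p$, whose level at $p$ shrinks to $T$. Put
$$\tH^1_T=\Q_p\otimes\varprojlim_n\varinjlim_j H^1(S_j(\C),\Z/p^n).$$
The form $f$ occurs in the cohomology of no $S_j$, since its level is prime to $p$. It does occur in the limit. In \S\ref{sec:constr} we construct from $\phi$ an element
$$\Phi\in\Hom_{\GQ}(V,\tH^1_T)\otimes_{\Q_p}\Q_{p^2}.$$

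\begin{theorem}\label{main1}
The space $\Hom_{\GQ}(V,\tH^1_T)$ has dimension $2$, and the two coordinates of $\Phi$ form a basis of it.
\end{theorem}

Now let $K$ be a real quadratic field, of discriminant $d_K$, in which \emph{$p$ and $q$ are inert and the primes dividing $M$ split}. Each class $\fa$ of the narrow class group $\Cl^+(K)$ gives a closed geodesic $\Delta_\fa$ on every $S_j(\C)$, compatibly in $j$, hence a linear form on $\tH^1_T$. Let $\lambda^\pm$ generate the two eigenspaces of complex conjugation on $H_1(E(\C),\Z)$. Let $\omega$ be the differential on $E$ with $\phi^*\omega=2\pi i f(z)dz$. It defines an isomorphism $\log:E(\Q_{p^2})\otimes\Q\to\Q_{p^2}$.

\begin{definition}
The \emph{Stark--Heegner points} $P^\pm_\fa\in E(\Q_{p^2})\otimes\Q$ are defined by
$$\langle\Phi(z),\Delta_\fa\rangle=\langle z,\lambda^+\rangle\log P_\fa^++\langle z,\lambda^-\rangle\log P_\fa^-\qquad(z\in V).$$
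\end{definition}

By Theorem \ref{main1}, the four $\Q_p$-coordinates of $\log P_\fa^\pm$ are the geodesic periods of a basis of the $f$-eigenspace of $\tH^1_T$. The construction of $\Phi$ serves to normalize this basis, once and for all $K$.

Let $\psi$ be a genus character of $K$, that is, a character of $\Cl^+(K)$ with $\psi^2=1$. It corresponds to a factorization $d_K=d_1d_2$ into fundamental discriminants, with Dirichlet characters $\chi_1,\chi_2$, and
$L(E/K,\psi,s)=L(E,\chi_1,s)L(E,\chi_2,s)$.
The two factors have opposite signs. We number them so that the first has sign $-1$. Put
$$w=\chi_1(-1),\qquad \Omega^w=\int_{\lambda^w}\omega,\qquad n_q=-\mathrm{ord}_q\,j(E),\qquad P_\psi=\sum_{\fa}\psi(\fa)P_\fa^w.$$

\begin{theorem}\label{main2}
For every genus character $\psi$, the point $P_\psi$ comes from a global point in $(E(\Q(\sqrt{d_1}))\otimes\Q)^{\chi_1}$. Its N\'eron--Tate height is
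$$\hat h(P_\psi)=C_w\,n_q\,\frac{\sqrt{d_K}\,L'(E/K,\psi,1)}{(\Omega^w)^2},$$
where $C_+$ and $C_-$ are non-zero absolute constants. In particular $P_\psi\ne0$ if and only if $L'(E/K,\psi,1)\ne0$.
\end{theorem}

\begin{remark}
a) The right-hand side does not involve $p$. Infinitely many $p$-adic constructions therefore produce the same rational point, up to sign (Corollary \ref{indep}).

b) As in \cite{BD}, the proof compares $P_\psi$ with a Heegner point, so it gives no new rational points. For characters of order greater than $2$ we only have a conjecture (\S\ref{sec:compl}). Curves with no prime of multiplicative reduction are not treated.
\end{remark}

\subsection{Outline of the proof}

Bertolini and Darmon put $f$ in a Hida family whose members of higher weight have sign $+1$ over $K$. For those members they compare real and imaginary quadratic periods by factoring central $L$-values. We keep this idea, but at a good prime the sign is constant along finite slope families. We use instead the whole completed Hecke algebra. It contains many forms of weight $2$ which are supercuspidal at $p$ and have sign $+1$ over $K$.

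Let $X$ be the set of supersingular points of $X_0(N)$ in characteristic $p$, with a trivialization of the formal group. The logarithm of the image in $E$ of the canonical lift is a continuous Hecke eigenfunction $v$ on $X/T$. The set $X/T$ is also the set of edges in the reduction of the tower $(S_j)$ modulo $q$, and this turns $v$ into the class $\Phi$. We thus have two measures on $X/T$: a geodesic period $\cP$, whose value on $v$ gives $\log P_\psi$, and a sum $\cQ$ over CM points, whose value on $v$ is the logarithm of a Heegner point.

On a classical eigenform, Waldspurger's formula and the Picard--Lefschetz formula compute $(\cP/\cQ)^2$. The answer is the same for a second pair of periods, taken on quaternion algebras split at $p$. There $f$ itself is classical, so the ratio at $f$ is a ratio of classical periods. It remains to carry an identity between squares from the classical forms to $f$. This requires the module of measures on $X/T$ to be finitely generated over the Hecke algebra, and to have multiplicity one at $f$ for each character of the normalizer of $T$. Multiplicity one is read off the Lubin--Tate tower. Finite generation is the technical heart of the paper; it is a version in families of the following result.

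\begin{theorem}\label{main3}
Let $\Pi$ be an admissible Banach representation of $D^*/\Q_p^*$ over $\Q_p$ whose locally analytic vectors have an infinitesimal character. For every maximal torus $T'$, the space $\Pi^{T'}$ is finite-dimensional and consists of locally analytic vectors.
\end{theorem}

For a ramified torus the finiteness is due to Sorgdrager \cite{Sor} and Zhao \cite{Zhao}, and is seen on a graded module. The unramified torus, which is the one we need, acts nilpotently on that module. We handle it by a limiting argument, followed by a commutator computation in the manner of Chai \cite{Chai} and Ardakov--Wei--Zhang \cite{AWZ}.

\subsection{Plan of the article}
The class $\Phi$ and the periods are constructed in \S\ref{sec:constr}. Section \ref{sec:tori} proves finite generation, and \S\ref{sec:mult} multiplicity one. The classical periods are compared in \S\ref{sec:wald}. The interpolation and the proofs of Theorems \ref{main1} and \ref{main2} occupy \S\ref{sec:end}. Two corollaries and a conjecture are collected in \S\ref{sec:compl}.

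\section{Notation and conventions}\label{sec:not}

\begin{enumerate}
\item We fix embeddings of $\overline\Q$ in $\C$, $\overline\Q_p$, $\overline\Q_q$, and an isomorphism $\overline\Q_p\simeq\C$ compatible with the first two. We write $\GQ$ for the absolute Galois group of $\Q$, $I_\ell$ for an inertia group, and $F_\infty$ for complex conjugation. The component $\pi$ of $f$ at $p$ is an irreducible unramified principal series.

\item We treat two cases in parallel. In each there are an indefinite quaternion algebra $B$ and a definite one $B'$, identified away from $q$ and $\infty$. They are ramified at the following places.
$$\begin{array}{l|c|c}
 & B & B'\\ \hline
\text{quaternionic case} & p,\ q & p,\ \infty\\
\text{split case} & \text{none} & q,\ \infty
\end{array}$$
Let $H,H'$ be the adjoint groups and $H_p=H(\Q_p)=H'(\Q_p)$. At $\ell\ne p$ we choose the standard Eichler order of level $N$ if the algebra is split, and the maximal order otherwise. Their units define tame levels $U^p$ and $U'^p$. Put $X=H'(\Q)\backslash H'(\A_f)/U'^p$. For $W\subset H_p$ compact open, $S_W$ is the smooth projective curve over $\Q$ whose complex points, apart from cusps, are $H(\Q)\backslash H(\A)/\mathrm{PSO}_2\,U^pW$.

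\item Write $B\otimes\Q_p=\Q_p\langle\eta,\varpi\rangle$ with $\eta^2=a$, $\varpi^2=p'$ and $\eta\varpi=-\varpi\eta$, where $p'$ is a uniformizer of $\Q_p$. In the quaternionic case $a$ is a non-square unit and $T=\Q_p(\eta)^*/\Q_p^*$. In the split case $a=1$ and $T=\Q_p(\varpi)^*/\Q_p^*$; there are then two choices, indexed by the ramified quadratic character $\delta$ attached to $\Q_p(\varpi)$. Let $T^0\subset T$ be the image of the units and $\widetilde T$ the normalizer of $T$. The group $\widetilde T/T^0$ is finite and killed by $2$. Put
$$Z_0=p^3\eta,\qquad Z_1=p^2\varpi,\qquad Z_2=p^2\eta\varpi,\qquad\gamma_i=\exp Z_i.$$
The $Z_i$ span a Lie lattice $\mathfrak u$. The group $U=\exp\mathfrak u$ is uniform and normalized by $\widetilde T$. We put $U_j=U^{p^j}$.

\item We write $\tH^1$ for the completed cohomology of the tower $(S_{U_j})$, and $\tH^1_T$ for that of the tower $S_j=S_{T^0U_j}$. Both have coefficients in $\Q_p$.

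\item Consider the closed algebra generated by the $T_\ell$, $\ell\nmid Np$, acting on the direct sum of the spaces $\cC^0(X,\Z_p)$ of the two cases. Let $\TT$ be its local factor at the maximal ideal $\mathfrak m$ attached to $E[p]$. It is noetherian and carries a two-dimensional Galois representation (cf.\ \cite[\S5.1]{DLB}). In each case $\cC$ denotes the direct summand of $\cC^0(X,\Z_p)_{\mathfrak m}$ on which the Atkin--Lehner involutions at $\ell\mid N$ act as on $f$, or on its local Jacquet--Langlands transfer. The locally constant functions in $\cC\otimes\overline\Q_p$ are sums of eigenforms. These correspond to newforms $g$ of weight $2$ and trivial character, which we call \emph{classical points} of $\TT$. We write $\cC[g]\subset\cC\otimes\overline\Q_p$ and $\cC[f]\subset\cC\otimes\Q_p$ for the eigenspaces. If $s$ is a character of $\widetilde T/T^0$, an exponent $s$ denotes the subspace on which $\widetilde T$ acts by $s$. Locally constant functions are dense in $\cC^s$, since $X/T^0$ is profinite.

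\item We fix $t_0\in\TT$ with $t_0(f)\ne0$ such that \emph{every classical point $g$ with $t_0(g)\neq0$ has conductor $Np^n$ with $n\ne1$}. Such an element exists. Indeed, the Swan conductor at $\ell\mid N$ depends only on the residual representation. If $g$ is old at $\ell$, its Galois representation therefore has more $I_\ell$-invariants than $V$, and this is a closed condition on $\mathrm{Spec}\,\TT[1/p]$. The forms of conductor $Np$ are finite in number.

\item Let $d_i,d_j$ be coprime fundamental discriminants, one of which may be $1$, with characters $\chi_i,\chi_j$. We put $K_{ij}=\Q(\sqrt{d_id_j})$ and $\psi_{ij}=\chi_i\circ\mathrm{Nm}=\chi_j\circ\mathrm{Nm}$. This character is unramified at all finite places, and $L(g/K_{ij},\psi_{ij},s)=L(g,\chi_i,s)L(g,\chi_j,s)$.
\end{enumerate}

\section{Shimura curves, canonical lifts and toric periods}\label{sec:constr}

In this section we construct $\Phi$ and the two measures to be compared.

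\subsection{Reduction at $q$}

For $W=U_j$, the curve $S_W$ has a regular semistable model over the maximal unramified extension of $\Z_q$. The dual graph is bipartite, and its set of edges is $X/W$. Orient the edges from even to odd vertices. In the quaternionic case the coboundaries are then the functions which are old at $q$; in the split case they factor through the reduced norm. These are the theorems of \v Cerednik--Drinfeld \cite{BC} and of Deligne--Rapoport \cite{DR}. The descriptions are compatible with $H_p$ and with the $T_\ell$.

The Berkovich space of $S_W$ over $\C_q$ retracts onto this graph, and that of $S_j$ onto its quotient by $T^0$. Topological $H^1$ injects into \'etale $H^1$. Passing to the limit we get bounded equivariant maps
$$\iota:\cC\to(\tH^1)^{I_q},\qquad\iota:\cC^{T^0}\to(\tH^1_T)^{I_q}.$$
An element of the kernel is a coboundary modulo every power of $p$, so it is killed by $t_0$. Similarly, the Berkovich space of $E$ retracts onto a circle. We fix a generator $e$ of its integral $H^1$; it spans $V^{I_q}$.

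\begin{lemma}\label{Phi}
For $u\in\cC[f]$ there is a unique $\Phi_u\in\Hom_{\GQ}(V,\tH^1)$ with $\Phi_u(e)=\iota(u)$. The map $u\mapsto\Phi_u$ is injective and equivariant. The same holds with $\cC[f]^{T^0}$ and $\tH^1_T$.
\end{lemma}

\begin{proof}
By the Eichler--Shimura relation and Chebotarev's theorem, every element of $\GQ$ satisfies, on the $f$-eigenspace of $\tH^1$, its characteristic polynomial on $V$. Since $V$ is absolutely irreducible, this eigenspace is $V\otimes\Hom_{\GQ}(V,\tH^1)$ by \cite{BLR}. Its $I_q$-invariants are $e\otimes\Hom_{\GQ}(V,\tH^1)$. Injectivity follows from $t_0(f)\ne0$.
\end{proof}

\subsection{The function $v$}\label{sec:v}

We are here in the quaternionic case. Fix a supersingular elliptic curve $A_0$ over $\overline\F_p$. By Deuring's theory, $X$ classifies triples $(A,C,i)$, where $(A,C)$ is a supersingular point of $X_0(N)(\overline\F_p)$ and $i:A_0[p^\infty]\simeq A[p^\infty]$ is taken modulo $\Z_p^*$.

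The group $A_0[p^\infty]$ has a canonical lift, to which the action of $\Z_p[\eta]$ extends \cite{Gro}. By the Serre--Tate theorem, $i$ then determines a lift of $(A,C)$. All these data are defined over $\F_{p^2}$ for the models whose Frobenius is $-p$, so the lift is defined over $\Z_{p^2}$. We obtain a continuous map
$$x:X/T\to X_0(N)(\Q_{p^2}),$$
compatible with the $T_\ell$ and with the Atkin--Lehner involutions. As $\log$ kills torsion,
$$v=\log\circ\,\phi\circ x\ \in\ \cC[f]^T\otimes\Q_{p^2}.$$
We define $\Phi=\Phi_v$. The idea of evaluating on such an orbit of lifts is due to Howe \cite{Howe}.

\subsection{Toric periods}\label{sec:periods}

We return to both cases. To a quadratic field $F$ attach the algebra $B$ if $F$ is real, and $B'$ if $F$ is imaginary. We call $F$ \emph{adapted} if the following conditions hold:
\begin{itemize}
\item $F\otimes\Q_p$ is isomorphic to the field defining $T$;
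\item the primes dividing $M$ split in $F$;
\item $q$ is inert in $F$ if the algebra is ramified at $q$, and split otherwise;
\item $d_F<-4$ if $F$ is imaginary.
\end{itemize}
Such a field embeds in its algebra. Choose an adelic element $h$ such that conjugation by $h^{-1}$ carries $\cO_F\otimes\Z_\ell$ into the chosen order for $\ell\ne p$, gives $T$ at $p$, and gives the diagonal torus at the places dividing $N\infty$ which split in $F$. Let $\psi$ be a genus character of $F$.

If $F$ is imaginary we put, for $u\in\cC^{T^0}$,
$$\cQ_\psi(u)=\sum_{t\in\Cl(F)}\psi(t)u(th).$$

If $F$ is real, $F^*\backslash\A_F^*/\A^*\widehat\cO_F^*$ is a union of circles indexed by $\Cl^+(F)$, oriented by the diagonal torus. The map $t\mapsto th$ sends it to every $S_j(\C)$. This defines the geodesics $\Delta_\fa$. Put $\Delta_\psi=\sum\psi(\fa)\Delta_\fa$. Complex conjugation acts on $S_j(\C)$ by right multiplication by $\mathrm{diag}(-1,1)_\infty$ \cite{Shi}. Hence $F_\infty\Delta_\psi=w\Delta_\psi$, where $w$ is the value at $-1$ of either archimedean component of $\psi$. As $V$ is irreducible, we may fix $\sigma\in\GQ$, depending only on $w$, with $\langle\sigma e,\lambda^w\rangle\ne0$. We put
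$$\cP_\psi(u)=\langle\sigma\,\iota(u),\Delta_\psi\rangle .$$

Both $\cP_\psi$ and $\cQ_\psi$ are $\Z_p$-valued linear forms on $\cC^{T^0}$. In the quaternionic case, with $F=K$, the definitions give
\begin{equation}\label{Pv}
\cP_\psi(v)=\langle\Phi(\sigma e),\Delta_\psi\rangle=\langle\sigma e,\lambda^w\rangle\log P_\psi.
\end{equation}

In the quaternionic case an adapted imaginary field satisfies the Heegner hypothesis for $N$, and $p$ is inert in it. The $p$-divisible group of a Heegner point of conductor $1$ is then the canonical lift. So we can choose $h$ such that the $x(th)$ form a Galois orbit of Heegner points, and
\begin{equation}\label{Qv}
\cQ_\psi(v)=\log y_\psi,\qquad y_\psi=\sum_{t\in\Cl(F)}\psi(t)\,\phi(x(th)).
\end{equation}

\section{Restriction to a compact torus}\label{sec:tori}

Let $\Lambda=\Z_p[[U]]$, and let $D(U)$ be the algebra of locally analytic distributions on $U$. The aim of this section is the following result. Its case $r=0$ contains Theorem \ref{main3}.

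\begin{proposition}\label{finite}
Let $\sM$ be a finitely generated $\Lambda$-module without $p$-torsion, with a commuting continuous action of $\Z_p[[x_1,\dots,x_r]]$. Suppose that the Casimir element acts on $D(U)\otimes_\Lambda\sM$ as $c(x_1,\dots,x_r)$, where $c$ is a rigid analytic function on the open unit polydisc. Let $\gamma=\gamma_1$; in the quaternionic case we also allow $\gamma=\gamma_0$.

a) The module $\sM/(\gamma-1)\sM$ is finitely generated over $\Z_p[[x_1,\dots,x_r]]$.

b) If $r=0$, every $\gamma$-invariant vector in the Banach space dual to $\sM$ is locally analytic for $U$.
\end{proposition}

Put $b_i=\gamma_i-1$. We use Lazard's filtration $F^\bullet\Lambda$ \cite{Laz}, in which $b_1,b_2$ have degree $1$ and $b_0,p$ have degree $2$. Its graded ring is a commutative polynomial ring. Thus $\overline\Lambda=\Lambda/p$ has graded ring $\F_p[b_0,b_1,b_2]$. A module $L$ is filtered by $F^jL=F^j\Lambda\cdot L$. We put $\overline\sM=\sM/(p,x_1,\dots,x_r)\sM$.

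\subsection{The symbol of the Casimir element}

The argument for the next lemma is Sorgdrager's \cite{Sor,SorTh}. We include it because we need it in families and in both cases.

\begin{lemma}\label{casimir}
The elements $b_0$ and $ab_1^2-b_2^2$ act nilpotently on $\gr\overline\sM$.
\end{lemma}

\begin{proof}
We use the following remark twice. Let $L$ be a $\Z_p$-module without torsion, with a decreasing filtration such that $L^j=L$ for $j\le0$ and $pL\cap L^j\subset pL^{j-k}$ for some $k\geq 1$ and all $j$. For $0<\eps\le1/k$ put $L_\eps^t=\sum_{i\geq 0,\ i+\eps j\ge t}p^iL^j$. Then $pL\cap L_\eps^t=pL_\eps^{t-1}$. So the filtration $(L^t_\eps)$ is induced by a seminorm on $L[1/p]$. We call the corresponding valuation the \emph{weight}, and denote the completion by $\widehat L_\eps$.

We first make $c$ bounded. By the Artin--Rees lemma the remark applies to $\sM$ filtered by the powers of $(x_1,\dots,x_r)$. Fix a suitable $\eps$ and an integer $m>1/\eps$. The operators $y_i=x_i^m/p$ strictly increase the weight. Let $\sM_1$ be the image of $\sM[[y_1,\dots,y_r]]$ in $\widehat\sM_\eps$. It is finitely generated over $\Lambda[[y]]$ and has no $p$-torsion. The elements of $(p,x,y)\sM_1$ have positive weight, and the elements of $\sM$ of positive weight are those of $(p,x)\sM$. Hence $\sM_1/(p,x,y)\sM_1=\overline\sM$. After the substitution $x_i^m=py_i$, the series $c$ converges $p$-adically to an element of $\Z_p[[x,y]][1/p]$.

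The ring $\Lambda[[y]]$ is complete for $F^\bullet$ and has a noetherian graded ring, so it has the Artin--Rees property \cite{LvO}. The remark therefore applies to $(\sM_1,F^\bullet)$ for all small $\eps$. The completion is a Banach $D(U)$-module which receives $D(U)\otimes_\Lambda\sM$. The Casimir element acts on it as $c$, which is bounded independently of $\eps$. Up to a scalar this element is
$$Z_0^2+\frac{p^2}{p'}\,(aZ_1^2-Z_2^2),\qquad Z_i=\log(1+b_i).$$
Take $\eps=\theta/p^n$ with $n$ large and $\frac1{p-1}<\theta<\frac p{2(p-1)}$. In each series $Z_i$ the unique term of lowest weight is $b_i^{p^n}/p^n$. After multiplication by $p^{2n}$, the two parts of the Casimir element thus have weights $4\theta$ and $1+2\theta$, while $p^{2n}c$ has arbitrarily large weight. Since $p\ge5$, we can take $\theta$ on either side of $1/2$.

For $\theta<1/2$ we obtain $b_0^{2p^n}F^j\sM_1\subset F^{j+4p^n+1}\sM_1+p\sM_1$. For $\theta>1/2$ we divide by $p$ and obtain $(ab_1^{2p^n}-b_2^{2p^n})F^j\sM_1\subset F^{j+2p^n+1}\sM_1+p\sM_1$. The lemma follows.
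\end{proof}

In particular $\gr\overline\sM$ is finitely generated over $\F_p[b_1]$. Its graded pieces have bounded dimension, and $b_1$ is bijective between them in large degrees. In the quaternionic case the same is true of
$$\Theta=b_1b_2^p-b_1^pb_2.$$
Indeed $\Theta\equiv-2b_1^pb_2$ modulo $ab_1^2-b_2^2$, because $a$ is not a square. So $\Theta$ vanishes on the support only at the origin.

\subsection{The unramified torus}

\begin{lemma}\label{rigid}
Assume that we are in the quaternionic case. Let $L$ be a $\overline\Lambda$-module with a separated filtration $L=L^0\supset L^1\supset\cdots$, compatible with that of $\overline\Lambda$. Suppose that the graded pieces have bounded dimension and that $\Theta$ is injective on $\gr L$. Then $L^{\gamma_0}=0$.
\end{lemma}

\begin{proof}
As $b_1$ divides $\Theta$, the module $\gr L$ is free of finite rank $\rho$ over $\F_p[b_1]$. Hence $L$ is free of rank $\rho$ over $\F_p[[b_1]]$. Suppose that $z\ne0$ is fixed by $\gamma_0$.

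Fix $j$, and let $\xi_0,\xi_1,\xi_2:U_j\to\F_p$ be the coordinates on $U_j/U_{j+1}$ in the basis $(\gamma_i^{p^j})$. Let $\mu\in\F_p[[U_j]]$ be a measure with $\mu z=0$. We claim that the measures $\xi_1\mu$ and $\xi_2\mu$ also kill $z$.

We have $[Z_0,Z_1]=2p^3Z_2$, $[Z_0,Z_2]=2ap^3Z_1$ and $[\mathfrak u,\mathfrak u]\subset p^2\mathfrak u$. Put $\tau=\gamma_0^{p^k}$ and $n=j+k+3$. For $g\in U_j$ these relations give
$$\tau^{-1}g\tau g^{-1}\equiv(\gamma_1^{p^n})^{-2a\xi_2(g)}(\gamma_2^{p^n})^{-2\xi_1(g)}\pmod{U_{n+1}}.$$
Integrating $\tau^{-1}g\tau-g=(\tau^{-1}g\tau g^{-1}-1)g$ against $\mu$, we find
$$\tau^{-1}\mu\tau-\mu\equiv-2a\,b_1^{p^n}(\xi_2\mu)-2\,b_2^{p^n}(\xi_1\mu)\pmod{F^{2p^n}\overline\Lambda}.$$
The left-hand side kills $z$. So $z_1=a(\xi_2\mu)z$ and $z_2=(\xi_1\mu)z$ satisfy $b_1^{p^n}z_1+b_2^{p^n}z_2\in L^{2p^n}$ for all $n\ge j+3$. If they are not both zero, let $i$ be maximal such that both lie in $L^i$, and let $\bar z_1,\bar z_2$ be their images in $\gr^iL$. For $n$ large we have $b_1^{p^n}\bar z_1+b_2^{p^n}\bar z_2=0$. The equations for $n$ and $n+1$ have determinant $\Theta^{p^n}$. Hence $\bar z_1=\bar z_2=0$, a contradiction. This proves the claim.

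The annihilator of $z$ in $\F_p[[U_j]]$ is therefore stable under multiplication by the characteristic functions of the $p^2$ fibres of $(\xi_1,\xi_2)$. As $\gamma_0$ fixes $z$, it follows that $\F_p[[U_j]]z$ is the direct sum of $p^2$ translates of $\F_p[[U_{j+1}]]z$. By induction $L$ contains a direct sum of $p^{2j}$ non-zero $\F_p[[U_j]]$-submodules. But $L$ is free of rank $\rho p^j$ over $\F_p[[b_1^{p^j}]]$. This is impossible once $p^j>\rho$.
\end{proof}

\begin{lemma}\label{loss}
There is $k$ such that $F^{j+k}\overline\sM\subset(\gamma-1)F^j\overline\sM$ for all $j\ge0$.
\end{lemma}

\begin{proof}
For $z$ in the Pontryagin dual of $\overline\sM$, let $\deg z$ be the least $j\ge0$ such that $z$ kills $F^j\overline\sM$. By duality we must bound $\deg z-\deg((\gamma-1)z)$. For $\gamma=\gamma_1$ this is clear, because $b_1$ is bijective on the graded module in large degrees.

For $\gamma=\gamma_0$, suppose that $\deg z_n-\deg(b_0z_n)\to\infty$. Choose a non-principal ultrafilter, and put
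$$\nu(\mu)=\lim_n\,\bigl(\deg z_n-\deg(\mu z_n)\bigr)\in\mathbf N\cup\{\infty\}\qquad(\mu\in\overline\Lambda).$$
Then $\nu^{-1}(\infty)$ is a left ideal which contains $b_0$ but not $1$. The quotient $L$ has a separated filtration given by $\nu$. Each $\gr^iL$ embeds in an ultraproduct of duals of graded pieces of $\overline\sM$ whose degrees tend to infinity. So the $\gr^iL$ have bounded dimension, and $\Theta$ is injective on $\gr L$. The image of $1$ in $L$ is a non-zero vector fixed by $\gamma_0$, contrary to Lemma \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
By Lemma \ref{loss} with $j=0$, the group $\overline\sM/(\gamma-1)\overline\sM$ is finite. Part a) follows from the topological Nakayama lemma.

For b), choose $k'$ with $p\sM\cap F^j\sM\subset pF^{j-k'}\sM$ for all $j$. Lemma \ref{loss} gives
$$F^{j+k}\sM\subset(\gamma-1)F^j\sM+pF^{j-k'}\sM.$$
An invariant vector $z$ therefore satisfies $z(F^{j+k}\sM)\subset p\,z(F^{j-k'}\sM)$. So $\|b_0^{\alpha_0}b_1^{\alpha_1}b_2^{\alpha_2}z\|$ decreases exponentially in $\alpha_0+\alpha_1+\alpha_2$. This is Amice's criterion for local analyticity.
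\end{proof}

\begin{corollary}\label{fg}
In both cases, and for every character $s$ of $\widetilde T/T^0$, the $\TT$-module $\sN^s=\Hom(\cC^s,\Z_p)$ is finitely generated.
\end{corollary}

\begin{proof}
The group $U$ acts freely on $X$ with finitely many orbits, so $\sM=\Hom(\cC,\Z_p)$ is finite projective over $\Lambda$. By \cite[\S9]{DPS}, the Casimir element acts on $D(U)\otimes_\Lambda\sM$ through a rigid analytic function on the generic fibre of $\mathrm{Spf}\,\TT$, given by the Sen polynomial. (This holds on the locally algebraic vectors, which are dense.) Write $\TT$ as a quotient of a power series ring, lift this function to the polydisc, and apply Proposition \ref{finite} a) with $\gamma\in T^0$.
\end{proof}

\section{The Lubin--Tate tower and multiplicity one}\label{sec:mult}

Put $\Pi=\Hom_{\GQ}(V,\tH^1)$, an admissible Banach representation of $H_p$. We bound its toric eigenspaces, using two known descriptions of $\Pi^{\rm an}$.

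Let $(\mathcal M_n)$ be the Lubin--Tate tower over $\C_p$, with its \'etale period map to $\mathbf P^1$ \cite{GH}. For a $D^*$-equivariant line bundle $\mathcal F$ on $\mathbf P^1$, put
$$\tau(\mathcal F)=\Bigl(\varinjlim_nH^1_c(\mathcal M_n,\mathcal F)\Bigr)\otimes_{\mathcal H}\pi,$$
where $\mathcal H$ is the Hecke algebra of $\GL_2(\Q_p)$. Let $J_1,J_2$ be the locally analytic inductions of the two unramified characters whose smooth induction is $\pi$.

\begin{theorem}\label{known}
After extension of scalars to $\C_p$, the following hold.

a) In the split case, $\Pi^{\rm an}$ is the quotient of $J_1\oplus J_2$ by a copy of $\pi$.

b) In the quaternionic case, $d:\tau(\cO)\to\tau(\Omega^1)$ is an isomorphism, and $\Pi^{\rm an}$ is isomorphic to both sides.
\end{theorem}

Part a) is due to Pan \cite[\S7.3]{Pan}. Under mild conditions on $E[p]$ at $p$ it follows from \cite{Em} and \cite{Col,LXZ}. Part b) is \cite[Theorem 1.1]{LSW}, the counterpart for $D^*$ of the main theorem of \cite{DLB}. At a general tame level, both descriptions hold with multiplicity the dimension of the invariants in the prime-to-$p$ part of the automorphic representation; for b) see the product formula \cite[Proposition 1.3]{LSW}. At our level this dimension is $1$.

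\begin{proposition}\label{mult}
a) In the split case, let $s$ be a character of $\widetilde T/T^0$ which occurs in $\pi$. Then $\dim\Pi^s\le1$.

b) In the quaternionic case, $\dim\Pi^s\le1$ for each of the two characters $s$ of $\widetilde T/T$.

The same bounds hold for $\cC^s[f]$.
\end{proposition}

\begin{proof}
The last assertion follows from the others by Lemma \ref{Phi}. The Casimir element kills $\Pi^{\rm an}$ by Theorem \ref{known}. Hence $\Pi^s\subset\Pi^{\rm an}$ by Proposition \ref{finite} b).

a) The torus $T$ acts simply transitively on $\mathbf P^1(\Q_p)$. So $\pi^s$ is a line, spanned by a nowhere vanishing section $\varphi$, and $J_i=\varphi\cdot\mathrm{LA}(T)$. Differentiation embeds $J_i/\pi$ in $\varphi\cdot\mathrm{LA}(T)\,dt$, where $dt$ is an invariant differential. In the latter space, the vectors on which $T$ acts by $s$ are the multiples of $\varphi\,dt$. An element of $\widetilde T$ outside $T$ sends $dt$ to $-dt$. Therefore $(J_i/\pi)^s=0$, and $\Pi^s$ lies in the smooth vectors of $\Pi$, which form one copy of $\pi$.

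b) A generator of the Lie algebra of $T$ defines a vector field $\xi$ on $\mathbf P^1$. Its zeros are simple and form a set $Y$ of two points, exchanged by $\widetilde T$. It acts on differentials as $d\circ i_\xi$, where $i_\xi$ is the contraction (cf.\ \cite[\S3.4]{DLB}). As $d$ is injective on $\tau(\cO)$, the $T$-invariants of $\tau(\Omega^1)$ lie in the kernel of $i_\xi:\tau(\Omega^1)\to\tau(\cO)$. Consider the exact sequence
$$0\to\Omega^1\xrightarrow{\ i_\xi\ }\cO\to\cO_Y\to0.$$
The fibres of the period map at infinite level are torsors under $\GL_2(\Q_p)$. So $\varinjlim H^0_c(\mathcal M_n,\cO_Y)$ is the sum of two copies of $\mathcal H$. The tensor product is right exact, and we obtain an exact sequence
$$\mathrm{Ind}_T^{\widetilde T}\pi\to\tau(\Omega^1)\to\tau(\cO)\to0.$$
Here $T$ acts on $\pi$ through an embedding of $\Q_{p^2}^*$ in $\GL_2(\Q_p)$. Invariants under a compact group are exact on smooth representations, and $\dim\pi^T=1$. So $\tau(\Omega^1)^T$ is a quotient of the regular representation of $\widetilde T/T$.
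\end{proof}

\section{Waldspurger's formula and monodromy}\label{sec:wald}

We now compare the two periods on classical forms. Let $F$ and $F'$ be adapted fields for the same case and the same torus $T$, with $F$ real and $F'$ imaginary. Let $\psi,\psi'$ be genus characters of $F,F'$ which agree on $T$ and on the diagonal tori at the primes dividing $M$. Let $w$ be the sign of $\psi$.

\begin{proposition}\label{wald}
Let $g$ be a classical point of conductor $Np^n$. Let $u\in\cC[g]$ be non-zero and locally constant, with $T$ acting on it by $\psi_p$. There is $A(u)\ne0$ such that
\begin{align*}
\cQ_{\psi'}(u)^2&=A(u)\,|d_{F'}|^{1/2}\,L(g/F',\psi',1),\\
\cP_\psi(u)^2&=\kappa(g)\,A(u)\,d_F^{1/2}\,L(g/F,\psi,1).
\end{align*}
The number $\kappa(g)$ depends only on $g$, $w$ and $\sigma$; in particular \emph{it is the same in the two cases}. Moreover, for a non-zero absolute constant $c_w$,
$$\kappa(f)=c_w\,n_q\,\frac{\langle\sigma e,\lambda^w\rangle^2}{(\Omega^w)^2}\int_{E(\C)}\omega\wedge\bar\omega.$$
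\end{proposition}

\begin{proof}
\emph{The automorphic form attached to $\iota(u)$.} Let $V_g$ be the $g$-eigenspace in the complex $H^1$ of the abelian variety attached to $g$. It has a Hodge decomposition and, through $\overline\Q_p\simeq\C$, an action of $\GQ$. Choose generators $\omega_g$ of $V_g^{1,0}$, $e_g$ of $V_g^{I_q}$, and $\lambda_g$ of the $w$-eigenspace of $F_\infty$ on $V_g^*$. For $g=f$ take $\omega$, $e$ and $\lambda^w$.

Let $W=U_j$ fix $u$. By Faltings' isogeny theorem, the $g$-eigenspace of $H^1(S_W(\C),\C)$ is a sum of copies of $V_g$, compatibly with both structures. So there is a unique morphism $\Phi_u:V_g\to H^1(S_W(\C),\C)$ with $\Phi_u(e_g)=\iota(u)$. The class $\Phi_u(\omega_g)$ corresponds to a holomorphic automorphic form $\varphi$ on $H$. This form is new away from $p$, and $T$ acts on it by $\psi_p$. The class $\Phi_u(F_\infty\omega_g)$ corresponds to the translate $\varphi^-$ of $\varphi$ by $\mathrm{diag}(-1,1)_\infty$. The linear form $\langle\Phi_u(\cdot),\Delta_\psi\rangle$ is a multiple of $\lambda_g$, so
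\begin{equation}\label{w1}
\cP_\psi(u)=\frac{\lambda_g(\sigma e_g)}{\lambda_g(\omega_g)}\int_{\Delta_\psi}\Phi_u(\omega_g).
\end{equation}
Up to an absolute constant, the last integral is the adelic toric period of $\varphi$.

\emph{Its Petersson norm.} Let $\mathsf N$ be the monodromy operator at $q$, and choose $e'\in V_g(1)$ with $\mathsf Ne'=e_g$. The Picard--Lefschetz formula gives $\mathsf N\Phi_u(e')=\iota(u')$, where the values of $u'$ are, up to a universal sign, the pairings of $\Phi_u(e')$ with the vanishing cycles. Both $u'$ and $u$ are orthogonal to the coboundaries, the latter because $g$ is cuspidal and new at $q$. As $\iota(u')=\iota(u)$, we get $u'=u$. Hence
$$\Phi_u(e')\cup\Phi_u(e_g)=\pm\sum_{z\in X/W}u(z)^2,$$
with a universal sign. An alternating form on the plane $V_g$ is determined by one value. Therefore
\begin{equation}\label{w2}
\int_{S_W(\C)}\Phi_u(\omega_g)\wedge\Phi_u(F_\infty\omega_g)=m_g\sum_{z\in X/W}u(z)^2,
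\end{equation}
where $m_g\ne0$ depends only on $(V_g,\omega_g,e_g)$. The same computation for $E$, whose dual graph is a polygon with $n_q$ edges, gives $m_f=n_q\int\omega\wedge\bar\omega$.

Let $\langle\ ,\ \rangle$ denote the bilinear Petersson pairings for the Tamagawa measures. These measures are products of local measures which depend only on the local algebras. So \eqref{w2} says that
\begin{equation}\label{w3}
\frac{\langle\varphi,\varphi^-\rangle}{\mathrm{vol}(U^p_q)}=c\,m_g\,\frac{\langle u,u\rangle}{\mathrm{vol}(U'^p_q)},
\end{equation}
with $c\neq0$ absolute. The volume at $q$ is $\zeta_q(2)^{-1}/(q+1)$ if the algebra is split at $q$, and $\zeta_q(2)^{-1}/(q-1)$ otherwise. Also $\langle u,u\rangle\ne0$, because $u$ spans the $\psi_p$-eigenline of a self-dual representation and $\psi_p^2=1$.

\emph{Waldspurger's formula.} Give $\widehat\cO_F^*/\widehat\Z^*$ volume $1$. By \cite{Wal}, \cite[Theorem 1.4]{YZZ}, the product of the toric periods of $\varphi$ and $\varphi^-$ is
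$$c'\,|d_F|^{1/2}\,\frac{L(g/F,\psi,1)}{L(\mathrm{ad}\,g,1)}\,\langle\varphi,\varphi^-\rangle\prod_\ell\alpha_\ell.$$
Here $c'\ne0$ includes the archimedean factor, and depends only on the signature of the field and on $w$. In the unitary normalization,
$$\alpha_\ell=\frac{L_\ell(1,\chi_F)\,L_\ell(1,\mathrm{ad}\,g)}{\zeta_\ell(2)\,L_\ell(\frac12,g/F,\psi)}\int_{F_\ell^*/\Q_\ell^*}\Xi_\ell(h^{-1}th)\,\psi(t)\,dt,$$
where $\Xi_\ell$ is the local matrix coefficient with $\Xi_\ell(1)=1$. The period of $\varphi^-$ is $w$ times that of $\varphi$. The same formula holds for the pair $(u,u)$ and the field $F'$, and then the period is $\cQ_{\psi'}(u)$.

The local factors are as follows (see \cite[\S3]{CST}).
\begin{itemize}
\item For $\ell\nmid Np$ we have $\alpha_\ell=1$, also when $\ell$ ramifies in the field.
\item For $\ell\mid Mp$ the local data of the two periods are identical. The common factor is non-zero: at $\ell\mid M$ the newvector is a test vector for an unramified character of the diagonal torus, and at $p$ the integrand is $1$.
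\item At $q$, in the split algebra, the Kirillov model of the Steinberg representation gives $\alpha_q=\zeta_q(1)/\zeta_q(2)=1+1/q$. In the division algebra the integrand is $1$ and $\alpha_q=1-1/q$.
\end{itemize}
So the product of $\alpha_q$ and the volume at $q$ equals $\zeta_q(2)^{-1}/q$ for all four algebras. Together with \eqref{w1} and \eqref{w3}, this proves the proposition, with $\kappa(g)=c_w\,m_g\,\lambda_g(\sigma e_g)^2/\lambda_g(\omega_g)^2$.
\end{proof}

\section{Interpolation and end of the proof}\label{sec:end}

We return to the field $K=K_{12}$ and the character $\psi=\psi_{12}$ of Theorem \ref{main2}. Let $\beta$ be the component of $\chi_2$ at $p$; it is unramified.

\subsection{Auxiliary characters}

If $\chi$ is quadratic of conductor prime to $N$, the sign of $L(E,\chi,s)$ is that of $L(E,s)$ times $\chi(-N)$. Friedberg and Hoffstein \cite[Theorem B]{FH} showed the following. Prescribe the components of $\chi$ at finitely many places, including those dividing $N\infty$. If the sign is $+1$, infinitely many such $\chi$ have $L(E,\chi,1)\ne0$. If it is $-1$, infinitely many have $L'(E,\chi,1)\neq 0$.

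Choose $\chi_3$, with $d_3$ prime to $Npd_K$ and $|d_3|>4$, such that $L(E,\chi_3,1)\ne0$ and
$$\chi_3(\ell)=\chi_2(\ell)\ \text{ for }\ell\mid Mp,\qquad\chi_3(q)=-\chi_2(q),\qquad\chi_3(-1)=-\chi_2(-1).$$
For each of the two ramified quadratic characters $\delta$ of $\Q_p^*$, choose $\chi_4=\chi_4^\delta$, with $d_4$ prime to $Nd_Kd_3$, such that $L(E,\chi_4,1)\ne0$ and
$$\chi_4(\ell)=\chi_2(\ell)\ \text{ for }\ell\mid N,\qquad\chi_{4,p}=\beta\delta,\qquad\chi_4(-1)=\chi_2(-1).$$
In both choices the sign is that of $L(E,\chi_2,s)$, namely $+1$.

The fields $K_{12},K_{13}$ are adapted in the quaternionic case. The fields $K_{24},K_{34}$ are adapted in the split case, for the torus attached to $\delta$. Both pairs satisfy the hypotheses of \S\ref{sec:wald}, with the same $w$. We write
$$\cP=\cP_{\psi_{12}},\qquad\cQ=\cQ_{\psi_{13}},\qquad\cP_\delta=\cP_{\psi_{24}},\qquad\cQ_\delta=\cQ_{\psi_{34}}.$$

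In the split case $f$ is a classical point. The character $\beta\circ\det$ of $T$ occurs once in $\pi$. Let $u_\delta\in\cC[f]$ be a locally constant function with rational values spanning this eigenline, and let $s_\delta$ be the character by which $\widetilde T$ acts on it. By Proposition \ref{wald} we have $\cQ_\delta(u_\delta)\ne0$, and
\begin{equation}\label{ratio}
r_\delta:=\frac{\cP_\delta(u_\delta)}{\cQ_\delta(u_\delta)}\qquad\text{satisfies}\qquad r_\delta^2=\kappa(f)\,\Bigl|\frac{d_2}{d_3}\Bigr|^{1/2}\frac{L(E,\chi_2,1)}{L(E,\chi_3,1)}.
\end{equation}

\subsection{The identity at classical points}

We recall the results of Tunnell, Saito and Prasad (\cite{Tun,Sai} and \cite[Theorem 4]{Pra}). Let $\varrho$ be a generic irreducible representation of $\PGL_2(\Q_p)$, and let $\varrho'$ be its transfer to $D^*/\Q_p^*$, possibly zero. Let $T_\alpha$ be the torus attached to a quadratic character $\alpha\ne1$. Then $\dim\varrho^{T_\alpha}+\dim\varrho'^{T_\alpha}=1$, and
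$$\varrho^{T_\alpha}\ne0\iff\eps(\varrho)\,\eps(\varrho\otimes\alpha)\,\alpha(-1)=1.$$
The non-trivial coset of the normalizer acts by $\eps(\varrho)$ on $\varrho^{T_\alpha}$, and by $-\eps(\varrho)$ on $\varrho'^{T_\alpha}$.

\begin{lemma}\label{classical}
In the quaternionic case there is a character $s_0$ of $\widetilde T/T$ with the following property. Let $g$ be a classical point with $t_0(g)\ne0$, and let $u\in\cC^s[g]$ be non-zero and locally constant.

a) If $s\ne s_0$, then $\cP(u)=\cQ(u)=0$.

b) If $s=s_0$, there are $\delta$ and a non-zero $u'\in\cC^{s_\delta}[g]$, in the split case, such that
$$\cP(u)^2\,\cQ_\delta(u')^2=\cQ(u)^2\,\cP_\delta(u')^2.$$
\end{lemma}

\begin{proof}
Let $\varrho$ be the twist by $\beta$ of the component of $g$ at $p$. The character $s$ determines $\eps(\varrho)$, and conversely. Let $s_0$ be the character for which $\eps(\varrho)=\eps(\pi\otimes\beta)$. Away from $p$, the forms $g$ and $f$ have the same conductor and the same Atkin--Lehner signs. The signs of $L(g,\chi_2,s)$ and $L(g,\chi_3,s)$ are thus both equal to $\eps(\varrho)/\eps(\pi\otimes\beta)$. If $s\ne s_0$, both central values vanish, and a) follows from Proposition \ref{wald}.

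Assume that $s=s_0$, and let $p^n$ be the conductor of $\varrho$. The unramified quadratic twist multiplies $\eps(\varrho)$ by $(-1)^n$. Since $\varrho'^T\ne0$, the integer $n$ is odd. It is at least $3$ because $t_0(g)\ne0$. The two twists $\varrho\otimes\delta$ therefore also have conductor $p^n$. They differ by the unramified quadratic twist, so they have opposite root numbers. Hence $\varrho^{T_\delta}\ne0$ for exactly one $\delta$.

As $g$ is new at $q$, it transfers to the definite algebra of the split case. We obtain a locally constant $u'\in\cC[g]$ on which $T_\delta$ acts by $\beta\circ\det$. The normalizer acts on $u'$ by $s_\delta$, because $\eps(\varrho)=\eps(\pi\otimes\beta)$. By Proposition \ref{wald}, both sides of the identity are equal to
$$\kappa(g)\,A(u)A(u')\prod_{i=1}^4|d_i|^{1/2}L(g,\chi_i,1).\qedhere$$
\end{proof}

\subsection{The identity at $f$}

The next argument follows the pattern of Emerton's proof of local-global compatibility (\cite{Em}; see also the appendix of \cite{DLB}). A finitely generated Hecke module carries information from the classical points to a given point.

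\begin{proposition}\label{interp}
For one of the two characters $\delta$ and one choice of sign, we have $\cP=\pm r_\delta\cQ$ on the quaternionic space $\cC[f]^T$.
\end{proposition}

\begin{proof}
Let $s\ne s_0$. By Lemma \ref{classical} a), the forms $t_0\cP$ and $t_0\cQ$ vanish on all locally constant functions of $\cC^s$, hence on $\cC^s$. So $\cP=\cQ=0$ on $\cC^s[f]$. It remains to treat $\cC^{s_0}[f]$, which we may assume to be non-zero.

The $\TT$-module $\sN^{s_0}$ and the two modules $\sN^{s_\delta}$ are finitely generated, by Corollary \ref{fg}. Their fibres at $f$ are dual to $\cC^{s_0}[f]$ and $\cC^{s_\delta}[f]$. These are lines by Proposition \ref{mult}. The fibre of $\sN^{s_\delta}$ is spanned by $\cQ_\delta$, since $\cQ_\delta(u_\delta)\ne0$. By Nakayama's lemma there are $\mu\in\sN^{s_0}$ and a multiple $t\in\TT$ of $t_0$, with $t(f)\ne0$, such that
$$t\sN^{s_0}\subset\TT\mu,\qquad t\sN^{s_\delta}\subset\TT\cQ_\delta\quad\text{for both }\delta.$$
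Choose elements $x,y,z_\delta$ of $\TT$ with
$$t\cP=x\mu,\qquad t\cQ=y\mu,\qquad t\cP_\delta=z_\delta\cQ_\delta.$$
Then $z_\delta(f)=t(f)r_\delta$. We claim that
$$R=t\prod_\delta\,(t^2x^2-z_\delta^2y^2)$$
kills $\cC^{s_0}$. By density it suffices to show that $R(g)=0$ whenever $\cC^{s_0}[g]$ contains a non-zero locally constant function $u$. We may assume $t(g)\ne0$. Take $\delta$ and $u'$ as in Lemma \ref{classical} b). Some element of $\sN^{s_0}$ is non-zero on $u$, so $\mu(u)\ne0$. In the same way $\cQ_\delta(u')\ne0$. The identity of the lemma, multiplied by $t(g)^4$ and divided by $\mu(u)^2\cQ_\delta(u')^2$, becomes $t(g)^2x(g)^2=z_\delta(g)^2y(g)^2$. This proves the claim.

As $\cC^{s_0}[f]\ne0$, it follows that $R(f)=0$. Hence $x(f)=\pm r_\delta\,y(f)$ for some $\delta$, which is the assertion.
\end{proof}

\subsection{Proofs of Theorems \ref{main2} and \ref{main1}}

\begin{proof}[Proof of Theorem \ref{main2}]
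Apply Proposition \ref{interp} to $v$. By \eqref{Pv} and \eqref{Qv},
\begin{equation}\label{final}
\log P_\psi=\pm\,r\,\log y_{\psi_{13}},\qquad r=\frac{r_\delta}{\langle\sigma e,\lambda^w\rangle}.
\end{equation}

We show that $r$ is rational. Work in the split case, on a curve $S_j$ whose level fixes $u_\delta$. By functoriality of the toric parts of N\'eron models, $\theta\mapsto\theta^*e$ maps $\Hom_\Q(\mathrm{Jac}\,S_j,E)\otimes\Q$ to the $f$-eigenspace in the rational $H^1$ of the dual graph. By Faltings' theorem and the argument of Lemma \ref{Phi}, this map is bijective after tensoring with $\Q_p$. So it is bijective, and $\iota(u_\delta)=\theta^*e$ for some $\theta$. Then
$$\cP_\delta(u_\delta)=\langle\sigma e,\theta_*\Delta_{\psi_{24}}\rangle,\qquad\theta_*\Delta_{\psi_{24}}\in\Q\,\lambda^w.$$
As $\cQ_\delta(u_\delta)\in\Q^*$, we get $r\in\Q$.

The Heegner point $y_{\psi_{13}}$ lies in the sum of the $\chi_1$- and $\chi_3$-eigenspaces of $E(\overline\Q)\otimes\Q$. The second one is zero by Kolyvagin's theorem \cite{Kol}, since $L(E,\chi_3,1)\ne0$. By \eqref{final}, $P_\psi=\pm r\,y_{\psi_{13}}$ is a global point of the required kind.

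Finally, the Gross--Zagier formula (\cite{GZ}, \cite[Theorem 1.1]{CST}) gives
$$\hat h(y_{\psi_{13}})=c\,\frac{|d_1d_3|^{1/2}\,L'(E,\chi_1,1)\,L(E,\chi_3,1)}{\int_{E(\C)}\omega\wedge\bar\omega},$$
with $c\neq0$ absolute. By \eqref{ratio} and the value of $\kappa(f)$,
$$r^2=c_w\,n_q\,\frac{\int_{E(\C)}\omega\wedge\bar\omega}{(\Omega^w)^2}\,\Bigl|\frac{d_2}{d_3}\Bigr|^{1/2}\frac{L(E,\chi_2,1)}{L(E,\chi_3,1)}.$$
The product of these two expressions is the height formula, with $C_w=c\,c_w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The kernel of $\tH^1_T\to\tH^1$ comes from the cohomology of $T$ with values in $H^0$, so it is Eisenstein. Hence $\Hom_{\GQ}(V,\tH^1_T)$ embeds in $\Pi^T$, which has dimension at most $2$ by Proposition \ref{mult}.

By Lemma \ref{Phi}, it remains to see that the values of $v$ do not lie on a $\Q_p$-line of $\Q_{p^2}$. By \cite{FH}, for either value of $\chi_1(p)$ there is a quadratic character $\chi_1$ of conductor prime to $Np$, with sign $-1$ and $L'(E,\chi_1,1)\ne0$. There is then $\chi_3$ with $L(E,\chi_3,1)\ne0$ such that $K_{13}$ is imaginary and adapted. By \eqref{Qv} and the theorems of Gross--Zagier and Kolyvagin, $\cQ_{\psi_{13}}(v)$ is non-zero, and Frobenius acts on it by $\chi_1(p)$. So the span of the values of $v$ meets both eigenlines of Frobenius.
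\end{proof}

\section{Complements: two corollaries and a conjecture}\label{sec:compl}

\begin{corollary}\label{indep}
Fix $E$, $K$ and a genus character $\psi$. Up to sign, the global point $P_\psi$ is the same for all primes $p\ge5$ of good reduction which are inert in $K$ and for which $E[p]$ is irreducible.
\end{corollary}

\begin{proof}
If $L'(E/K,\psi,1)=0$, the point is zero for every $p$. Otherwise the space $(E(\Q(\sqrt{d_1}))\otimes\Q)^{\chi_1}$ is a line, by Kolyvagin's theorem. A point on this line is determined up to sign by its height.
\end{proof}

Let $K^+$ be the narrow Hilbert class field of $K$. The prime $p\cO_K$ splits completely in it, so $K^+$ embeds in $\Q_{p^2}$. Theorem \ref{main2} and Darmon's conjecture \cite{Dar} suggest the following statement.

\begin{conj}\label{conjecture}
The points $P_\fa^\pm$ come from $E(K^+)\otimes\Q$. The group $\mathrm{Gal}(K^+/K)$, identified with $\Cl^+(K)$ by the suitably normalized reciprocity map, permutes them by translating $\fa$.
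\end{conj}

\begin{corollary}
Conjecture \ref{conjecture} holds when $\Cl^+(K)$ is killed by $2$.
\end{corollary}

\begin{proof}
Every character $\psi$ of $\Cl^+(K)$ is then a genus character. We have $\sum\psi(\fa)P_\fa^{-w}=0$, because $F_\infty\Delta_\psi=w\Delta_\psi$. By Theorem \ref{main2}, the sum $\sum\psi(\fa)P_\fa^w$ lies in the $\psi$-eigenspace of $E(K^+)\otimes\Q$. Fourier inversion concludes.
\end{proof}

For a character of larger order the $L$-function does not factor, and our method gives no information.

\end{document}
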